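\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Lel}{Lel}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title[Supercritical Liouville equations on K\"ahler manifolds]
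{Improved Moser-Trudinger inequalities and supercritical Liouville equations on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Complex Monge-Amp\`ere equations, K\"ahler packings, Min-max schemes.}

\subjclass[2020]{32W20, 32Q20, 32J27, 35J20.}

\begin{abstract}
We study the Liouville (mean field) equation for the complex Monge-Amp\`ere operator, for large parameters at which its functional is unbounded from below. We show that every K\"ahler ball packing gives an improved Moser-Trudinger inequality, with no rationality assumption on the class, and we use it in a min-max scheme. On every non-projective compact K\"ahler manifold, and for every volume form, the equation is solvable for almost every parameter beyond a threshold independent of the volume form. On projective manifolds the same holds outside a fixed set of density zero.
\end{abstract}

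\maketitle

\section{Introduction}\label{s:in}

\noindent Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, with class $\alpha=[\omega]$ and volume $V=\alpha^n$. This paper concerns the equation
\begin{equation}\label{eq:main}
\frac{(\omega+dd^c\vp)^n}{V}=\frac{e^{-\g\vp}\mu}{\int_X e^{-\g\vp}\,d\mu},
\qquad \omega_\vp:=\omega+dd^c\vp>0 .
\end{equation}
Here $\g$ is a positive parameter, $\mu$ is a smooth volume form of mass one, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

The equation appears in Aubin's continuity method \cite{au}, and as a mean field equation at negative temperature \cite{be}. Geometrically, it says that $\omega_\vp$ is a twisted K\"ahler-Einstein metric:
\begin{equation}\label{eq:ke}
\Ric\omega_\vp=\g\,\omega_\vp+\eta,\qquad \eta=\Ric\mu-\g\omega\in c_1(X)-\g\alpha .
\end{equation}
We measure the parameter by the \emph{mass}
$$
\rho=\rho(\g)=\frac{\g^nV}{(n+1)^n}.
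$$
When $n=1$, the function $u=-\g\vp/2$ solves the regular Liouville equation, with parameter $4\pi\rho$ in the notation of \cite{mr}. That equation is solvable for every $\mu$ and every non-integer $\rho$, by a theorem of Djadli \cite{dj} which builds on \cite{djlw}, \cite{dm}. Our aim is a theorem of this kind for $n\ge2$, which we assume from now on.

\medskip

\noindent Solutions of \eqref{eq:main} are the critical points of the Ding functional
\begin{equation}\label{eq:I}
I_\g(\vp)=-\cE(\vp)-\frac1\g\log\int_Xe^{-\g\vp}d\mu,\qquad
\cE(\vp)=\frac1{(n+1)V}\sum_{p=0}^n\int_X\vp\,\omega_\vp^p\wedge\omega^{n-p},
\end{equation}
on the convex set $\cH=\{\vp\in C^\infty(X):\omega_\vp>0\}$. For $\g$ below the stability threshold $\delta(\alpha)$ this functional is coercive and has a minimizer. We refer to \cite{be}, \cite{bbegz}, \cite{zh}, \cite{dz} for this theory, and to \cite{bb}, \cite{dwz} for related Moser-Trudinger inequalities. Above the threshold $I_\g$ is unbounded from below, and solutions may fail to exist \cite{sz}. We are not aware of a general existence theorem in this range.

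On surfaces, saddle points are found by means of improved Moser-Trudinger inequalities. The one of Chen and Li \cite{cl} applies when the conformal volume spreads over separate regions, and it is proved with cutoff functions. Malchiodi and Ruiz \cite{mr} found a scaling invariant improvement, suited to singular equations. For $n\ge2$ there are two obstacles. A K\"ahler potential cannot be cut off. Moreover, the volume can concentrate along a subvariety, which meets many separate regions at once.

Our first result measures the gain by the size of the balls that can be packed at the given points.

\begin{thm}\label{t:mt}
Let $z_1,\dots,z_r\in X$ be distinct points, and let $E_i$ be the exceptional divisors of their blow-up. Suppose that $\alpha-\sum s_iE_i$ is a K\"ahler class. Then for every $\e>0$ there are neighborhoods $U_i$ of $z_i$ and a constant $C$ such that
\begin{equation}\label{eq:mt}
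(1-\e)\sum_{i=1}^r\frac{s_i^{n+1}}{(n+1)V}\,\log\int_{U_i}e^{-(n+1)\vp/s_i}\,d\mu\le-\cE(\vp)+C
\end{equation}
for all $\vp\in\cH$ with $\sup\vp=0$.
\end{thm}

\noindent We then show that the balls can be made to fill $X$, exactly or almost exactly, even when one center is placed in the worst possible position. This leads to the main result.

\begin{thm}\label{t:main}
Let $(X,\omega)$ be any compact K\"ahler manifold. There are an integer $j_0$ and numbers $\e_j\to0$ in $[0,1)$, depending only on $(X,\omega)$, with the following property. For every volume form $\mu$ and every integer $j\ge j_0$, equation \eqref{eq:main} has a smooth solution for almost every $\g$ such that
\begin{equation}\label{eq:win}
j<\rho(\g)<j+1-\e_j .
\end{equation}
If $X$ is not projective one can take $\e_j=0$, so that \eqref{eq:main} is solvable for almost every $\g$ with $\rho(\g)>j_0$.
\end{thm}

\begin{cor}\label{c:ke}
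For almost every $\g$ in the intervals \eqref{eq:win}, equation \eqref{eq:ke} has a solution for all $\eta$ in a $C^\infty$-open and dense set of closed real $(1,1)$-forms in $c_1(X)-\g\alpha$.
\end{cor}

\begin{rem}
The intervals \eqref{eq:win} have density one and are fixed before $\mu$ is chosen, so the result is not perturbative. Small parameters must be excluded in general. On the blow-up of $\PP^2$ at a point, with $\Ric\mu=\omega$, there is no solution for $6/7<\g\le1$, see \cite{sz}.
\end{rem}

\noindent The proof of Theorem \ref{t:main} follows the barycenter scheme of \cite{dm}. If $\rho>j$, the probability measures with at most $j$ atoms can be mapped into arbitrarily low sublevels of $I_\g$. If $\rho<j+1-\e_j$, Theorem \ref{t:mt} provides $j$ small balls such that low energy potentials cannot concentrate at one point of each ball and at one further point. This gives a linking, without any description of the whole sublevel. Struwe's monotonicity argument then produces a solution, with the Ricci iteration in place of the gradient flow.

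\medskip

\noindent Section \ref{s:pr} states the known results that we use. Section \ref{s:pack} constructs the packings. Section \ref{s:impr} proves Theorem \ref{t:mt} and its consequence for concentration. Section \ref{s:var} contains the min-max argument and some comments on what remains open.

\section{Notation and preliminaries}\label{s:pr}

\noindent We write $\MA(\vp)$ and $\mu_\g(\vp)$ for the left and right sides of \eqref{eq:main}, and $\Ent(\nu|\nu')=\int\log(d\nu/d\nu')\,d\nu$. The functional $\cE$ is increasing and concave, with differential $\MA$. Lelong numbers are normalized by $\Lel(\log|z|^2,0)=1$. For $\psi$ plurisubharmonic (psh), $\lct_0\psi$ is the supremum of the $c$ for which $e^{-c\psi}$ is integrable near $0$. For $f$ holomorphic we put $\lct_0f=\lct_0\log|f|^2$. The constant $C$ may change from line to line.

Subvarieties are irreducible. On a blow-up, classes are identified with their total pull-backs. For an effective $d$-dimensional cycle $Z$ in $X$ we set $\deg Z=\int_Z\omega^d$. Lelong's inequality gives
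\begin{equation}\label{eq:lelong}
\mult_zZ\le C\deg Z\qquad\text{for all }z\in X .
\end{equation}
If $d\ge1$ and $\tilde Z$ is the strict transform under the blow-up of points $x_l$, then
$$
\Big(t\alpha-\sum a_lE_l\Big)^d\cdot\tilde Z=t^d\deg Z-\sum a_l^d\mult_{x_l}Z .
$$

\subsection{Integrability, convexity and compactness}

\begin{pro}[\cite{dk}]\label{p:dk}
If psh functions $\psi_l$ converge to $\psi$ in $L^1$ near $0$ and $c<\lct_0\psi$, then $\int_Ue^{-c\psi_l}$ is bounded, for large $l$, on a fixed neighborhood $U$ of $0$. By Skoda's theorem this applies when $c\Lel(\psi,0)<1$.
\end{pro}

\begin{pro}[\cite{bn}]\label{p:bn}
Let $B\subset\C^n$ be a ball, let $\Omega\subset\C$ be open, and let $w(\zeta,z)$ be continuous and psh near $\Omega\times\bar B$. Let $\xi_\zeta$ be a holomorphic family of continuous linear functionals on the Bergman space of $B$. Then the logarithm of the norm of $\xi_\zeta$, with respect to $L^2(e^{-w(\zeta,\cdot)})$, is subharmonic.
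\end{pro}

\noindent This is stated in \cite{bn} for smooth weights. The continuous case follows by uniform approximation.

\begin{pro}[\cite{ch}]\label{p:geo}
Every $\vp\in\cH$ is joined to $0$ by a weak geodesic. This is a Lipschitz function $u_t(z)$ on $[0,1]\times X$ with $u_0=0$ and $u_1=\vp$, such that $u_{\operatorname{Re}\zeta}(z)$ is $\omega$-psh in $(\zeta,z)$ and $\cE(u_t)=t\,\cE(\vp)$.
\end{pro}

\begin{pro}\label{p:comp}
Suppose that $\psi_l\in\cH$ satisfy $\Ent(\MA(\psi_l)|\mu)\le C$ and $\Ent(\MA(\psi_l)|\mu_\g(\psi_l))\to0$. Then \eqref{eq:main} has a smooth solution.
\end{pro}

\begin{proof}
Normalize $\sup\psi_l=0$. By \cite[Theorem 2.17]{bbegz}, a subsequence converges strongly to a finite energy potential $\psi$. In particular $\MA(\psi_l)\to\MA(\psi)$. Since $\psi$ has zero Lelong numbers, $e^{-\g\psi_l}\to e^{-\g\psi}$ in every $L^p$. Pinsker's inequality gives $\MA(\psi)=\mu_\g(\psi)$. Then $\psi$ is bounded by \cite{ko} and smooth by \cite{szt}.
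\end{proof}

\subsection{K\"ahler classes and cycles}

We call a class pseudoeffective on a subvariety if its pull-back to a desingularization contains a closed positive current.

\begin{pro}\label{p:pos}
On a compact K\"ahler manifold the following hold.
\begin{enumerate}
\item[a)] \cite{dp} The K\"ahler cone is a connected component of the set of classes $\beta$ with $\beta^{\dim Z}\cdot Z>0$ for all subvarieties $Z$.
\item[b)] \cite{pa} A class which is pseudoeffective on every subvariety is nef.
\item[c)] \cite{de93} If $\beta$ is K\"ahler and $\sum a_l^n<\beta^n$, then $\beta$ contains a closed positive current with Lelong numbers at least $a_l$ at any given distinct points.
\end{enumerate}
\end{pro}

\noindent In this form b) follows from a). Indeed, let $\kappa$ be a K\"ahler class. If $\beta+s\kappa$ is nef and $s>0$, then it is nef and big on every subvariety, hence K\"ahler.

The space of cycles of $X$ has countably many components, all compact \cite{fu}. We need two further properties.

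\begin{pro}\label{p:cyc}
\begin{enumerate}
\item[a)] For almost every $x\in X^q$ the following holds. Given an effective cycle $Z$ and any $x'\in X^q$, there is an effective cycle $Z'$ of the same dimension and degree with $\mult_{x_l'}Z'\ge\mult_{x_l}Z$ for all $l$.
\item[b)] \cite{ca}, \cite{fu} Let $S$ be a compact subvariety of the space of cycles whose general member is reduced and irreducible. If all members pass through a common point, then $S$ is Moishezon.
\end{enumerate}
\end{pro}

\noindent For a), fix a component of the cycle space and lower bounds for the multiplicities. The tuples at which some member attains these bounds form an analytic subset of $X^q$. One removes those subsets which are proper.

\section{A packing argument}\label{s:pack}

\noindent For a tuple $x=(x_1,\dots,x_j)$ of distinct points, let $Y_x$ be the blow-up, with exceptional divisors $E_l$. For $y\in Y_x$ we consider, on the blow-up of $Y_x$ at $y$, the class
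$$
\Gamma(t,b,b')=t\alpha-b\sum_{l=1}^jE_l-b'E_y .
$$

\begin{pro}\label{p:pack}
\begin{enumerate}
\item[a)] Suppose that $X$ is not projective. For every large $j$ there is $x$ such that $\Gamma(t,b,b')$ is K\"ahler for all $y\in Y_x$, whenever $t^nV\ge j$, $0<b'<b\le1$ and $jb^n+b'^n<t^nV$.
\item[b)] Let $X$ be arbitrary and $\e\in(0,1)$. For every large $j$ there is $x$ such that $\Gamma(t,1-4\e/r,1-\e)$ is nef for all $y\in Y_x$, where $r=j+1$ and $t^nV=r+\e$.
\end{enumerate}
\end{pro}

\noindent For ample line bundles, full packings at sufficiently many very general points were recently obtained in \cite{oai}. For manifolds with no proper subvariety of positive dimension through a general point, see \cite{ev}. Here the class is arbitrary, and $y$ is chosen \emph{after} the other points.

We start with a criterion. The class $\Gamma(t,b,b')$ is K\"ahler for all $y$ if $0<b'<b$, $jb^n+b'^n<t^nV$ and
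\begin{equation}\label{eq:crit}
t^d\deg Z>b^d\Big(\sum_l\mult_{x_l}Z+\max_{z\in X}\mult_zZ\Big)
\end{equation}
for all subvarieties $Z\subset X$ of dimension $1\le d\le n-1$. Indeed, multiplicities do not increase when a point is blown up, so \eqref{eq:crit} takes care of strict transforms. Subvarieties of the exceptional divisors have positive degree because $0<b'<b$. These conditions persist as $b'<b$ decrease to values for which the class is K\"ahler. So Proposition \ref{p:pos} a) applies.

\begin{proof}[Proof of Proposition \ref{p:pack} a)]
Let $f$ be the algebraic reduction of $X$. By Moishezon's theorem its base has dimension $p<n$. Fix a coordinate polydisc $P=P'\times P''\subset\C^p\times\C^{n-p}$ on which $f$ is the projection to $P'$. Call a subvariety $Z$ \emph{vertical} if $Z\cap P$ has the form $W\times P''$.

\smallskip
\noindent\textbf{Step 1:} \emph{For each $z\in X$ there is a countable union $\cN_z$ of proper analytic sets which contains every non-vertical subvariety through $z$.}

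Let $S$ be a compact subvariety of the space of cycles through $z$. By countability and induction on $\dim S$, it is enough to treat the members $Z_s$ of a non-empty Zariski open subset of $S$. We may assume that they are reduced and irreducible, and that the family covers $X$.

By Proposition \ref{p:cyc} b) we may replace $S$ by a projective modification. Then $w\mapsto\{s:w\in Z_s\}$ defines a meromorphic map from $X$ to a Chow variety of $S$. The target is projective, so this map factors through $f$. Hence a general $Z_s$ is tangent to the fibres of $f$ on a dense open subset, in the sense that its tangent spaces contain theirs. Thus it is vertical.

\smallskip
\noindent\textbf{Step 2:} \emph{Choice of the points.}

Choose $x_1,\dots,x_j$ successively in $\frac12P$, with $x_l\notin\cN_{x_i}$ for $i<l$. If $p\ge1$, we also keep their projections to $P'$ at mutual distance at least $C^{-1}j^{-1/(2p)}$. Let $Z$ have dimension $1\le d\le n-1$. If it contains at most one $x_l$, then \eqref{eq:crit} follows from \eqref{eq:lelong} for large $j$.

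Otherwise $Z$ is vertical, so $p\ge1$ and $W$ has dimension $e=d-n+p$. Lelong's inequality on disjoint balls of $P'$ gives
$$
\sum_l\mult_{x_l}Z\le Cj^{e/p}\operatorname{vol}(W)\le Cj^{e/p}\deg Z .
$$
Now $t^d\ge C^{-1}j^{d/n}$, and $\frac dn-\frac ep=(n-d)(\frac1p-\frac1n)>0$. So \eqref{eq:crit} holds again for large $j$.
\end{proof}

\noindent Part b) needs three lemmas. The first adapts an argument of K\"uchle \cite{ku}, and fills $X$ up to a bounded number of balls.

\begin{lem}\label{l:A}
Given $A\ge1$ there is $t_0$ with the following property. For all $q$ and almost every $x\in X^q$, the class $t\alpha-\sum a_lE_l$ is nef whenever
$$
t\ge t_0,\qquad 0\le a_l\le A,\qquad \sum a_l^n+2^{n+1}A^n\le t^nV .
$$
\end{lem}

\begin{proof}
Nefness is a closed condition, so we may fix rational $t$ and $a_l$. By \eqref{eq:lelong} we can choose $t_0$ such that $t_0\alpha-AE$ is nef on every one-point blow-up.

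Let $S$ be a set of $s\ge2$ indices, and let $a_l'=\frac s{s-1}a_l$. Then
$$
\sum_{l\in S}a_l'^n\le\sum a_l^n+\frac{s(2^n-1)}{s-1}A^n<t^nV .
$$
For $i\in S$, Proposition \ref{p:pos} c) gives a positive current $T_i\in t\alpha$ with Lelong number at least $a'_l$ at $x_l$ for $l\in S\setminus\{i\}$. Its potential is finite at almost every choice of $x_i$. The set of $x$ admitting such a current, finite at $x_i$, is a projection of a Borel set and hence measurable. By Fubini's theorem it has full measure.

Take $x$ in all these sets. We apply Proposition \ref{p:pos} b). The class is nef on each $E_l$, and on strict transforms of subvarieties containing at most one $x_l$. For any other subvariety $Z$, let $S=\{l:x_l\in Z\}$. The average of the $T_i$, $i\in S$, has Lelong number at least $a_l$ at $x_l$ for $l\in S$. Its potential is not identically $-\infty$ on $Z$. So the class is pseudoeffective on $\tilde Z$.
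\end{proof}

\noindent Put $C_1=2^n+2^{2n+1}$. The next lemma says that, although the volume left over is bounded, all proper subvarieties keep a large degree.

\begin{lem}\label{l:B}
Let $\Lambda>0$. If $r$ is large and $t^nV\ge r$, then for almost every $x\in X^{r-C_1}$ and every subvariety $Z$ of dimension $1\le d\le n-1$,
$$
t^d\deg Z-\sum_l\mult_{x_l}Z>\Lambda .
$$
\end{lem}

\begin{proof}
We may take $t^nV=r$. Let $x$ be as in Lemma \ref{l:A} and Proposition \ref{p:cyc} a). Suppose that the inequality fails for $Z$, and write $m_l=\mult_{x_l}Z$. Lemma \ref{l:A}, with weight $2$ at $x_l$ and weight $1$ elsewhere, gives $m_l\le\Lambda$.

We shall let the points collide in groups of $s=k^n-1$, where $k$ depends only on $\Lambda$ and $n$. Fix points $q_1,\dots,q_s\in\C^n\subset\PP^n$ as in Lemma \ref{l:A}. An effective $d$-cycle of $\PP^n$ with multiplicity at least $m\le\Lambda$ at all of them has degree at least
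$$
ms(s+2^{n+1})^{-d/n}=mk^{n-d}-O(\Lambda k^{-d}).
$$
Degrees are integers. So we can fix $k$ for which this degree is at least $mk^{n-d}$.

Discard at most $(\Lambda+1)s$ indices, and divide the others into groups $G$ of size $s$ on which $m_l$ has a constant value $m_G$. Choose centers $p_G\in X$ as in Lemma \ref{l:A}, with $A=s^{1/n}$. In coordinates centered at $p_G$, place the points of $G$ at $hq_1,\dots,hq_s$. Proposition \ref{p:cyc} a) gives cycles $Z_h$ of degree $\deg Z$ with multiplicity at least $m_G$ at these points. Along a sequence $h\to0$ they converge to a cycle $Z_0$.

We claim that $\mult_{p_G}Z_0\ge m_Gk^{n-d}$. By Lelong's monotonicity formula and Bishop's compactness theorem, the dilated cycles $h^{-1}Z_h$ subconverge to a cycle in $\C^n$ whose density at infinity is at most $\mult_{p_G}Z_0$. By Stoll's theorem this cycle is algebraic, of degree equal to that density. It has multiplicity at least $m_G$ at each $q_i$, and the claim follows.

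Now apply Lemma \ref{l:A} to $Z_0$, with weights $s^{1/n}$ at the $p_G$ and $t_1^nV=r+2^{n+1}s$. Setting $\kappa=(k^n/s)^{1-d/n}>1$, we obtain
$$
t_1^d\deg Z\ge\kappa\sum_Gs\,m_G\ge\kappa\,\big(t^d\deg Z-C\big),
$$
with $C$ independent of $r$. As $r\to\infty$ we have $t_1/t\to1$, and $t^d\deg Z\to\infty$ by \eqref{eq:lelong}. This is a contradiction.
\end{proof}

\noindent The third lemma is a transcendental form of the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{ekl}, see also \cite{ks}. Kiselman's minimum principle \cite{ki} replaces derivatives of sections.

\begin{lem}\label{l:C}
Let $Y$ be a compact K\"ahler $n$-fold and $\e\in(0,1)$. Let $N$ be a nef class, and let $\beta$ be a class such that $N-\beta$ is the class of an effective divisor. Then the following holds for almost every $x\in Y$. Suppose that
\begin{equation}\label{eq:large}
N^d\cdot Z>(n/\e)^nN^n\quad\text{for all subvarieties }Z\ni x\text{ of dimension }1\le d\le n-1,
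\end{equation}
and that $\beta$ contains a K\"ahler current with Lelong numbers greater than $1$ at $x$ and at a point $y\ne x$. Then $\beta$ contains a closed positive current with Lelong numbers at least $1-\e$ at $x$ and $y$, whose potential is bounded below by $C\log\operatorname{dist}(\cdot,x)-C$ near $x$.
\end{lem}

\begin{proof}
\textbf{Step 1:} \emph{A family of currents.}

By \cite{de92} we may assume that the given current has analytic singularities $\frac1k\log|\mathcal I|^2$, where the ideal $\mathcal I$ vanishes to order at least $k$ at $x$ and $y$. For each $k$, the triples $(\mathcal I,x,y)$ with this vanishing form an analytic subspace of the product of the Douady space with $Y^2$. This space has countable topology \cite{fu}.

By generic smoothness and induction on dimension, we cover it by countably many locally closed balls $T$ of the following kind. The universal ideal on $Y\times T$ has a log resolution $\pi:\mathcal Y\to Y\times T$ by blow-ups, which is smooth over $T$ and restricts to a log resolution of each fibre. Let $\Delta$ be the divisor defined by the ideal, and let $F\ge0$ be an exceptional divisor with $-F$ relatively ample.

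For each rational $\delta>0$ choose $m$ such that the ideal $\cJ=\pi_*\mathcal O(-m(\Delta/k+\delta F))$ generates this line bundle. For $c\in\frac\e n\{0,\dots,n\}$, let $\cA_c\subset Y\times T$ be the common zero set of the derivatives along $T$, of order at most $cm$, of the local sections of $\cJ$.

These data form a countable collection. Consider the irreducible components of the sets $\cA_c$ whose projection to $Y$ is nowhere a submersion. By Sard's theorem their images form a null set. We take $x$ outside this set and outside the support of the divisor $N-\beta$.

Let our triple be the point $0\in T$, and suppose that the current dominates the K\"ahler form $\kappa$. On the fibre $\mathcal Y_0$ the class $\pi^*(\beta-[\kappa])-\Delta/k$ is nef. Hence $\pi^*\beta-\Delta/k-\delta F$ is K\"ahler there for small $\delta$. We extend a K\"ahler potential from this fibre and add a large multiple of $|\tau|^2$, where $\tau$ is the coordinate on $T$. Pushing forward, we get a $\theta$-psh function $\Psi$ on $Y\times\{|\tau|<R\}$, with $R<1$ and $\theta$ a smooth form in $\beta$, such that
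$$
\Psi=\tfrac1m\log|\cJ|^2+O(1).
$$
The universal ideal vanishes to order at least $k$ along the graphs of $x(\tau)$ and $y(\tau)$. So $\Psi$ has Lelong numbers at least $1$ at $(x,0)$ and $(y,0)$.

\smallskip
\noindent\textbf{Step 2:} \emph{Attenuation along $T$.}

Let $A_c=\{z:(z,0)\in\cA_c\}$. These are proper analytic subsets of $Y$, decreasing in $c$. Define
$$
\psi_c(z)=\inf_{0<h<R}\Big(\sup_{|\tau|\le h}\Psi(z,\tau)-c\log h^2\Big).
$$
If $g_a$ are local generators of $\cJ$, Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
\psi_c(z)\ge\frac1m\log\sum_a\sum_{|p|\le cm}|\partial_\tau^pg_a(z,0)|^2-C .
\end{equation}
So $\psi_c$ is locally bounded outside $A_c$, and it is $\theta$-psh by \cite{ki}. Taking $h=|z-z_0|$ in the infimum, we find
\begin{equation}\label{eq:att}
\Lel(\psi_c,z_0)\ge\Lel(\Psi,(z_0,0))-c .
\end{equation}
If no positive dimensional component of $A_\e$ contains $x$, then $\theta+dd^c\psi_\e$ is the required current. This follows from \eqref{eq:cauchy}, \eqref{eq:att} and the \L ojasiewicz inequality.

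\smallskip
\noindent\textbf{Step 3:} \emph{There is no such component.}

Otherwise we can choose components $Z_i$ of $A_{i\e/n}$ with $x\in Z_n\subset\dots\subset Z_0$ and dimensions between $1$ and $n-1$. Two consecutive ones coincide, say $Z=Z_i=Z_{i+1}$, of dimension $d$. Put $c=i\e/n$ and $c'=c+\e/n$.

Let $\mathcal Z$ be a component of $\cA_{c'}$ containing $Z\times\{0\}$. By the choice of $x$, the projection $\mathcal Z\to Y$ is generically a submersion. So the directions of $T$ span the normal space of $\mathcal Z$ at a general point. By Taylor's formula, $\cJ$ vanishes to order greater than $c'm$ along $\mathcal Z$. Then \eqref{eq:att} gives $\Lel(\psi_c,\cdot)\ge\e/n$ on $Z$.

Add to $\theta+dd^c\psi_c$ the divisor $N-\beta$ and the form $s\kappa$, with $s>0$. Write the sum as $\theta'+dd^c\psi$, where $\theta'$ is a K\"ahler form in $N+s[\kappa]$. Near a general point of $Z$, the function $\psi$ is locally bounded outside $Z$. There the currents $(\theta'+dd^c\max(\psi,-l))^{n-d}$ converge, as $l\to\infty$, to a current which dominates $(\e/n)^{n-d}[Z]$; see \cite[Chapter III, \S\S4, 7, 8]{debook}. Integrating against $\theta'^d$ and letting $s\to0$, we get
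$$
(\e/n)^{n-d}N^d\cdot Z\le N^n .
$$
This contradicts \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:pack} b)]
Fix an index $i$, and let $Y$ be the blow-up of $X$ at the $x_l$ with $l\ne i$. Choose a set $Q$ of $r-C_1$ such indices, and put
$$
\beta=t\alpha-\sum_{l\ne i}E_l,\qquad N=t\alpha-\sum_{l\in Q}E_l .
$$
For large $r$ and almost every choice of these points, $N$ is nef by Lemma \ref{l:A}, and $N^n=C_1+\e$. By Lemma \ref{l:B}, \eqref{eq:large} holds at all points outside the exceptional divisors.

Choose $a>1$ and $t'<t$ with $ra^n<t'^nV$. By Proposition \ref{p:pos} c), the class $t'\alpha-\sum_{l\ne i}E_l$ contains a positive current with Lelong numbers at least $a$ at any two distinct points of $Y$. For points on exceptional divisors this follows by taking weak limits. We add a K\"ahler current in the big class $(t-t')\alpha$. Thus the conclusion of Lemma \ref{l:C} holds for almost every $x_i$ and every $y\ne x_i$.

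By weak compactness of currents, that conclusion defines a $\sigma$-compact set of pairs $(x,y)$. So the set of $x\in X^j$ for which it fails at some $y$ is a projection of a Borel set, and Fubini's theorem applies. We can therefore fix $x$ which satisfies Lemma \ref{l:A} and has the following property. For all $i$ and all $y\in Y_x\setminus E_i$, the class
\begin{equation}\label{eq:Gi}
\Gamma(t,1,1-\e)+\e E_i
\end{equation}
is pseudoeffective on the strict transform of every positive dimensional subvariety through $x_i$.

We check Proposition \ref{p:pos} b) for $\Gamma=\Gamma(t,1-4\e/r,1-\e)$. This class is nef on the exceptional divisors, since $r\ge4$. For a subvariety $Z\subset X$ of positive dimension, let $S=\{l:x_l\in Z\}$.

If $|S|\ge r/4+1$, we average \eqref{eq:Gi} over the $i\in S$ with $y\notin E_i$. The class $\Gamma$ exceeds this average by an effective exceptional divisor. So it is pseudoeffective on $\tilde Z$.

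If $|S|<r/4+1$, then $t\alpha-2^{1/n}\sum_{l\in S}E_l$ is nef by Lemma \ref{l:A}. For large $t$, the class $t\alpha-(1-2^{-1/n})^{-1}E_y$ is pseudoeffective on $\tilde Z$, by \eqref{eq:lelong} applied to the blow-up of the image of $y$ in $X$. The convex combination with weights $2^{-1/n}$ and $1-2^{-1/n}$ shows that $\Gamma$ is pseudoeffective on $\tilde Z$.
\end{proof}

\section{Improved inequalities}\label{s:impr}

\noindent Berman and Berndtsson \cite{bb} derived Moser-Trudinger inequalities for line bundles from Proposition \ref{p:bn}, applied along geodesics. K.~Zhang \cite{zh} combined this with log canonical thresholds of bases of sections. We use these ideas on a ball, where no line bundle is needed.

Let $\mathcal P_K$ be the space of polynomials of degree at most $K$ on $\C^n$, and let $D=\dim\mathcal P_K$. The first lemma is a local form of the K-semistability of $\PP^n$. We prove it with the two-filtration argument of \cite{az}.

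\begin{lem}\label{l:lct}
If the $K$-jets at $0$ of holomorphic germs $f_1,\dots,f_D$ form a basis of $\mathcal P_K$, then $\lct_0(f_1\cdots f_D)\ge\frac{n+1}{KD}$.
\end{lem}

\begin{proof}
Let $v$ be a divisorial valuation whose center contains $0$, with log discrepancy $a(v)$. We must show that $\sum v(f_l)\le\frac{KD}{n+1}a(v)$.

Give the coordinates weights close to $1$, so that the monomials of degree at most $K$ have distinct weights, smaller than those of all other monomials. The span of the $f_l$ is filtered by $v$, and also by the lowest weight. Choose a basis $g_l$ adapted to both filtrations. Then $\sum v(f_l)\le\sum v(g_l)$.

The initial terms of the $g_l$ are, up to constants, all the monomials of degree at most $K$. So weighted dilations of $\prod g_l$, suitably normalized, converge to $(z_1\cdots z_n)^{KD/(n+1)}$. Proposition \ref{p:dk} gives $\lct_0\prod g_l\ge\frac{n+1}{KD}$, which implies the required bound for $\sum v(g_l)$.
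\end{proof}

\begin{pro}\label{p:loc}
Let $B=\{|z|^2<s\}$, $\omega_0=dd^c|z|^2$ and $\e>0$. There are a neighborhood $U$ of $0$ and a constant $C$ with the following property. Let $u_t(z)\le0$ be Lipschitz for $t\in[0,1]$ and $z$ near $\bar B$. Suppose that $u_0=0$ and that $|z|^2+u_{\operatorname{Re}\zeta}(z)$ is psh in $(\zeta,z)$. Then, with $g=-\partial_tu_t|_{t=0^+}$,
$$
(1-\e)\frac{s^{n+1}}{n+1}\log\int_Ue^{-(n+1)u_1/s}\,\omega_0^n\le\int_Bg\,\omega_0^n+C .
$$
\end{pro}

\begin{proof}
Fix $\sigma<s$ and $\delta\in(0,1)$. Let $k$ be large and $K=\lfloor k\sigma\rfloor$. On the Bergman space of $B$ consider the norms
$$
\|f\|_t^2=\int_B|f|^2e^{-k(|z|^2+u_t)}\omega_0^n .
$$
Inner products refer to $t=0$. Write $\|f\|_1^2=\langle e^{kA}f,f\rangle$, where $A\ge0$ is bounded and self-adjoint. The orthogonal projection $P$ onto $\mathcal P_K$ is the map taking $K$-jets at $0$.

\smallskip
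\noindent\textbf{Step 1:} \emph{A trace estimate.}

Let $\|f\|_0=1$, and put $\xi_\zeta(h)=\langle e^{k\zeta A/2}h,f\rangle$. The norm of $\xi_\zeta$ with respect to $\|\cdot\|_{\operatorname{Re}\zeta}$ is bounded on the strip $0\le\operatorname{Re}\zeta\le1$, and equals $1$ on its boundary. By Proposition \ref{p:bn} it is at most $1$. Hence
$$
\langle e^{ktA/2}f,f\rangle^2\le\|f\|_t^2,
$$
with equality at $t=0$. Differentiating there gives
\begin{equation}\label{eq:op}
\langle Af,f\rangle\le\int_Bg\,|f|^2e^{-k|z|^2}\omega_0^n .
\end{equation}

The integral of $|z^p|^2e^{-k|z|^2}\omega_0^n$ over $\C^n$ is $n!\,p!\,k^{-|p|-n}$. Since $\sigma<s$, the fraction of it carried by $B$ tends to $1$ as $k\to\infty$, uniformly for $|p|\le K$. So the normalized monomials $e_p$ satisfy
$$
\sum_{|p|\le K}|e_p|^2e^{-k|z|^2}\le(1+o(1))\frac{k^n}{n!}=(1+o(1))\frac D{\sigma^n}.
$$
Summing \eqref{eq:op} over them, we get
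\begin{equation}\label{eq:tr}
\frac1D\tr(PAP)\le\frac{1+o(1)}{\sigma^n}\int_Bg\,\omega_0^n ,
\end{equation}
where $o(1)$ does not depend on $u$.

\smallskip
\noindent\textbf{Step 2:} \emph{Functions with independent jets.}

Let $\Pi_\tau$ be the spectral projection of $A$ on $[0,\tau]$. The operators $Q_\tau=P\Pi_\tau P$ on $\mathcal P_K$ are right continuous in $\tau$ and increase to the identity. Let $\tau_l$ be the least $\tau\ge0$ for which $Q_\tau$ has at least $l$ eigenvalues $\ge\delta$. Then
\begin{equation}\label{eq:tau}
\sum_{l=1}^D\tau_l\le\frac1{1-\delta}\int_0^\infty\tr(1-Q_\tau)\,d\tau=\frac{\tr(PAP)}{1-\delta}.
\end{equation}

We choose $f_1,\dots,f_D$ inductively. At stage $l$ there is a unit vector $q_l\in\mathcal P_K$, orthogonal to $Pf_1,\dots,Pf_{l-1}$, with $\langle Q_{\tau_l}q_l,q_l\rangle\ge\delta$. Put $f_l=\Pi_{\tau_l}q_l$. Then $\|f_l\|_1^2\le e^{k\tau_l}$, and
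\begin{equation}\label{eq:fam}
\|f_l\|_0\le1,\qquad|\det(Pf_1,\dots,Pf_D)|\ge\delta^D .
\end{equation}

\smallskip
\noindent\textbf{Step 3:} \emph{Conclusion.}

Let $f=\prod f_l$, $\bar\tau=\frac1D\sum\tau_l$ and $\lambda=(n+1)/s$. H\"older's inequality gives $\int_B|f|^{2/D}e^{-ku_1}\omega_0^n\le Ce^{k\bar\tau}$. A second application gives
$$
\int_Ue^{-\lambda u_1}\omega_0^n\le Ce^{\lambda\bar\tau}\Big(\int_U|f|^{-\frac{2\lambda}{(k-\lambda)D}}\,\omega_0^n\Big)^{1-\lambda/k}.
$$
For large $k$ we have $K<(k-\lambda)s$, that is, $\frac\lambda{(k-\lambda)D}<\frac{n+1}{KD}$.

The tuples satisfying \eqref{eq:fam} form a compact family for locally uniform convergence, and this family does not depend on $u$. By Lemma \ref{l:lct} and Proposition \ref{p:dk}, the last integral is bounded on this family for some fixed $U$. Otherwise a convergent sequence of tuples would have unbounded integrals on shrinking balls.

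Thus $\frac1\lambda\log\int_Ue^{-\lambda u_1}\omega_0^n\le\bar\tau+C$. We conclude by \eqref{eq:tr} and \eqref{eq:tau}, taking $\sigma$ close to $s$, $\delta$ small and $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mt}]
We first find a K\"ahler form in $\alpha$ containing disjoint flat balls $\{|z|^2\le s_i\}$ centered at the $z_i$. This construction is familiar from \cite{ec}, \cite{wn}.

Choose $s_i<s_i'<s_i''$ such that $\alpha-\sum s_i''E_i$ is still K\"ahler, and push a K\"ahler form in this class down to $X$. In a chart $|w|\le1$ at $z_i$ the result is $dd^cG$, with $G=s_i''\log|w|^2+O(1)$. Let $H$ be smooth and strictly psh on $\C^n$, equal to $|z|^2$ near $\{|z|^2\le s_i\}$ and to $s_i'\log|z|^2+O(1)$ at infinity.

For a fixed large $C$ and all small $h$, the function $H(w/h)+s_i'\log h^2-C$ is less than $G-1$ near $|w|=1$. It is greater than $G+1$ on $|w|^2\le2s_ih^2$. Replacing $G$ by a regularized maximum of the two functions gives the desired form $\omega_\chi$. We normalize $\min\chi=0$.

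Now let $u_t$ be the geodesic from $0$ to $\vp-\chi\le0$ with reference form $\omega_\chi$, and let $g=-\partial_tu_t|_{t=0^+}$. By convexity in $t$ we have $u_t\le0$ and $g\ge0$. The concavity of $\cE$ gives
$$
t\,\big(\cE(\vp)-\cE(\chi)\big)=\cE(\chi+u_t)-\cE(\chi)\le\frac1V\int_Xu_t\,\omega_\chi^n .
$$
Hence $\frac1V\int_Xg\,\omega_\chi^n\le-\cE(\vp)+C$. We apply Proposition \ref{p:loc} on each ball and add the results.
\end{proof}

\noindent We now combine this with Section \ref{s:pack}. A point $z$ is a \emph{$\g$-concentration point} of a sequence $\vp_l\in\cH$ if
$$
\cE(\vp_l)+\frac1\g\log\int_Ue^{-\g\vp_l}d\mu\to+\infty\qquad\text{for every neighborhood }U\text{ of }z .
$$
If $I_\g(\vp_l)\to-\infty$ and $\mu_\g(\vp_l)\rightharpoonup\nu$, then every point of the support of $\nu$ is a $\g$-concentration point.

\begin{pro}\label{p:lb}
There are $j_0$ and $\e_j\to0$, independent of $\mu$ and with $\e_j=0$ if $X$ is not projective, such that the following holds. If $j\ge j_0$ and $\g$ satisfies \eqref{eq:win}, there are disjoint coordinate balls $B_1,\dots,B_j$ such that no sequence in $\cH$ has distinct $\g$-concentration points $z_0\in X$, $z_1\in B_1,\dots,z_j\in B_j$.
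\end{pro}

\begin{proof}
Let $t=\g/(n+1)$, so that $t^nV=\rho$. Put $\theta=2^{-n-2}/(n+1)$ and $c_n=2^{-n-1}\theta$.

\smallskip
\noindent\textbf{Step 1:} \emph{There are $x\in X^j$, $b\in[\frac12,1)$ and $b'\in(0,b)$ such that $\Gamma(t,b,b')$ is K\"ahler for all $y\in Y_x$, and}
\begin{equation}\label{eq:adm}
\rho-jb^n-b'^n<c_n\,j(1-b).
\end{equation}

Let $r=j+1$. If $X$ is not projective, we use Proposition \ref{p:pack} a) with $b'<b$ slightly below $(\rho/r)^{1/n}<1$.

In general, let $\lambda^n=\rho/(r+\e)$. Rescaling Proposition \ref{p:pack} b) shows that $\Gamma(t,b,b')$ is nef for $b=\lambda(1-4\e/r)$ and $b'=\lambda(1-\e)$. For these values the left side of \eqref{eq:adm} is at most $6n\e$, while $j(1-b)\ge(r-\rho)/(2n)$. So \eqref{eq:adm} holds if $r-\rho>12n^2\e/c_n$.

By \eqref{eq:crit} and \eqref{eq:lelong}, $\Gamma(t,hb,hb')$ is K\"ahler for small $h>0$. By convexity it is K\"ahler for all $h\in(0,1)$, and we take $h$ close to $1$. Since $\e$ can be taken arbitrarily small as $j\to\infty$, this defines $\e_j\to0$.

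\smallskip
\noindent\textbf{Step 2:} \emph{Application of Theorem \ref{t:mt}.}

Being K\"ahler is an open condition in families, and $Y_x$ is compact. So Step 1 remains valid for all tuples in a product of small balls $B_i$ around the $x_i$.

Suppose that $z_0,\dots,z_j$ are concentration points of $\vp_l$ as in the statement. Put $b_0=b'$ and $b_i=b$ for $i\ge1$, so that $t\alpha-\sum b_iE_i$ is K\"ahler. We normalize $\sup\vp_l=0$ and assume that $\vp_l\to\vp_\infty$ in $L^1$. For any $\e'>0$ and all sufficiently small neighborhoods $U_i$ of $z_i$, Theorem \ref{t:mt} gives
\begin{equation}\label{eq:J}
\frac{1-\e'}\rho\sum_{i=0}^jb_i^nJ_{i,l}\le-\cE(\vp_l)+C,\qquad
J_{i,l}=\frac{b_i}\g\log\int_{U_i}e^{-\g\vp_l/b_i}d\mu .
\end{equation}
Let $M_l=\min_i\frac1\g\log\int_{U_i}e^{-\g\vp_l}d\mu$. By assumption $M_l+\cE(\vp_l)\to+\infty$, and in particular $M_l>0$ for large $l$. H\"older's inequality gives $J_{i,l}\ge M_l$.

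At half of the points we can do better. Let $v_i=t\Lel(\vp_\infty,z_i)$. Intersecting the pseudoeffective class $t\alpha-\sum v_iE_i$ with $(t\alpha-\sum b_iE_i)^{n-1}$ gives $\sum b_i^{n-1}v_i\le\rho$. So $v_i\le2^{n+1}$ for at least $j/2$ indices $i\ge1$.

For these indices $\theta\g\Lel(\vp_\infty,z_i)\le\frac12$. By Proposition \ref{p:dk}, $\int_{U_i}e^{-\theta\g\vp_l}d\mu$ is bounded if $U_i$ is small. H\"older's inequality, for the exponents $\theta<1<1/b$, now gives
$$
J_{i,l}\ge\frac{1-\theta b}{1-\theta}M_l-C\ge\big(1+\theta(1-b)\big)M_l-C .
$$
Inserting these bounds in \eqref{eq:J}, we find
$$
\frac{1-\e'}\rho\big(jb^n+b'^n+c_nj(1-b)\big)M_l\le-\cE(\vp_l)+C .
$$
By \eqref{eq:adm}, the coefficient of $M_l$ is at least $1$ for small $\e'$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:main} and final remarks}\label{s:var}

\noindent Fix a large $j$ and two parameters $\g_-<\g_+$ satisfying \eqref{eq:win}. It is enough to solve \eqref{eq:main} for almost every $\g\in(\g_-,\g_+)$. Note that $I_\g(\vp)$ is non-increasing in $\g$.

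Let $X_j$ be the set of probability measures on $X$ supported on at most $j$ points, with the Wasserstein distance $W_1$. We first construct test functions. Bubbles cannot simply be added, so we take envelopes.

\begin{lem}\label{l:test}
For small $\e>0$ there is a continuous map $X_j\ni\sigma\mapsto\vp_{\e,\sigma}\in\cH$ with the following property. As $\e\to0$,
$$
\cE(\vp_{\e,\sigma})+\frac1\g\log\int_{B_z(\e)}e^{-\g\vp_{\e,\sigma}}d\mu\to+\infty,
$$
uniformly in $\sigma$, in $\g\in[\g_-,\g_+]$ and in the points $z$ with $\sigma(\{z\})\ge\e$. In particular $I_{\g_-}(\vp_{\e,\sigma})\to-\infty$ uniformly.
\end{lem}

\begin{proof}
Let $t=\g_-/(n+1)$, $\rho_-=\rho(\g_-)$ and $L=\log\e^{-2}$. For $z\in X$ take coordinates $w$ centered at $z$, with bounds uniform in $z$. Let $\chi$ be a cutoff supported in $|w|<\frac12$ and equal to $1$ for $|w|\le\frac14$. Put
$$
u_z=t^{-1}\chi(w)\log(|w|^2+\e^2)\le0 .
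$$
This function is $\omega$-psh if $j$, and hence $t$, is large in terms of $\omega$. It is at most $-L/t+C$ on $B_z(2\e)$.

The form $\beta_\e=dd^c\log(|w|^2+\e^2)$ satisfies $\int\beta_\e^n\le1$ and $\beta_\e\le C|w|^{-2}\omega$. So all terms of $\cE(u_z)$ are bounded except the one containing $\beta_\e^n$, and
$$
\cE(u_z)\ge-\frac L{(n+1)t^{n+1}V}-C=-\frac L{\g_-\rho_-}-C .
$$

Let $S\subset X$ have at most $j$ points. For $s\in[0,1]$ let $v_s$ be the largest $\omega$-psh function below $\min_{z\in S}su_z$. By \cite[Proposition 3.3]{da} and induction,
$$
\MA(v_s)\le\sum_{z\in S}\mathbf 1_{\{v_s=su_z\}}\MA(su_z).
$$
For $s'<s$ we have $v_s-v_{s'}\le0$ everywhere, and $v_s-v_{s'}\ge(s-s')u_z$ on $\{v_s=su_z\}$. Concavity gives
$$
\cE(v_s)-\cE(v_{s'})\ge\int(v_s-v_{s'})\MA(v_s)\ge(s-s')\sum_{z\in S}\int u_z\MA(su_z).
$$
Passing to the limit in Riemann sums, we get $\cE(v_1)\ge\sum_{z\in S}\cE(u_z)$.

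Approximate $v_1$ by a decreasing sequence in $\cH$ (see \cite{de92}) and use Dini's theorem. We obtain $\vp_S\in\cH$ such that
\begin{equation}\label{eq:test}
\cE(\vp_S)\ge-\frac{jL}{\g_-\rho_-}-C,\qquad
\vp_S\le-\frac{(n+1)L}{\g_-}+C\ \text{ on }\bigcup_{z\in S}B_z(2\e).
\end{equation}

Cover $X_j$ by finitely many balls of radius $\e^2$, whose centers have supports $S_a$. With a subordinate partition of unity $\theta_a$, define $\vp_{\e,\sigma}=\sum_a\theta_a(\sigma)\vp_{S_a}$. The energy bound in \eqref{eq:test} passes to $\vp_{\e,\sigma}$ by concavity.

If $\sigma(\{z\})\ge\e$ and $\theta_a(\sigma)>0$, then $z$ is within distance $\e$ of $S_a$. So the upper bound in \eqref{eq:test} holds for $\vp_{\e,\sigma}$ on $B_z(\e)$. This ball has measure at least $C^{-1}e^{-nL}$. The quantity in the statement is therefore at least $(1-j/\rho_-)L/\g_--C$, and $\rho_->j$.
\end{proof}

\noindent Let $B_i$ be the balls given by Proposition \ref{p:lb} for $\g_+$, with centers $x_i$ and centered coordinates $w_i$. Choose non-negative $\chi_i\in C_c^\infty(B_i)$ equal to $1$ near $x_i$. For a probability measure $\nu$ set
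$$
\Phi(\nu)=\Big(\int\chi_i\,d\nu,\int\chi_iw_i\,d\nu\Big)_{i=1}^j\in(\R\times\C^n)^j,
\qquad \mathbf p=\Big(\frac1{j+1},0\Big)_{i=1}^j .
$$

\begin{lem}\label{l:link}
\begin{enumerate}
\item[a)] There is $C_0$ such that $I_{\g_+}(\vp)\ge-C_0$ whenever $\Phi(\mu_{\g_+}(\vp))=\mathbf p$.
\item[b)] For small $\e$, the map $\sigma\mapsto\Phi(\mu_{\g_+}(\vp_{\e,\sigma}))$ omits $\mathbf p$, and it is not null-homotopic in the complement of $\mathbf p$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\sigma\in X_j$ and that $\Phi(\sigma)$ is a positive multiple of $\mathbf p$. Then $\sigma$ has exactly one atom in each $B_i$. This atom is $x_i$, and the weights are equal. So $\sigma=\sigma_*:=\frac1j\sum\delta_{x_i}$, and $\Phi(\sigma_*)=\frac{j+1}j\mathbf p$. In particular $\mathbf p\notin\Phi(X_j)$.

It follows that, if $\Phi(\nu)=\mathbf p$, the support of $\nu$ meets every $B_i$ and has at least $j+1$ points. By Proposition \ref{p:lb}, it cannot consist of $\g_+$-concentration points of a sequence. This proves a).

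The set $X_j$ is a compact polyhedron. Its subset $X_j\setminus X_{j-1}$ is a manifold of dimension $m=(2n+1)j-1$, and $X_{j-1}$ has codimension at least two. So $X_j$ has a fundamental class modulo $2$; compare \cite{dm}.

Consider the map $(\Phi-\mathbf p)/|\Phi-\mathbf p|$ from $X_j$ to $S^m$. The only preimage of $\mathbf p/|\mathbf p|$ is $\sigma_*$. Near $\sigma_*$ we have $\Phi(\sum t_i\delta_{z_i})=(t_i,t_iw_i(z_i))_i$, so the map is a local homeomorphism there. Its degree modulo $2$ is therefore $1$.

To prove b), it remains to see that the homotopy $\Phi\big((1-s)\sigma+s\mu_{\g_+}(\vp_{\e,\sigma})\big)$, $s\in[0,1]$, omits $\mathbf p$ for small $\e$. Otherwise we take $\e_l\to0$ and corresponding $s_l\to s$, $\sigma_l\to\sigma$, with $\mu_{\g_+}(\vp_{\e_l,\sigma_l})\rightharpoonup\nu$. By Lemma \ref{l:test}, the supports of both $\sigma$ and $\nu$ consist of $\g_+$-concentration points. But $\Phi((1-s)\sigma+s\nu)=\mathbf p$, which we have excluded.
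\end{proof}

\noindent Fix $\e$ as in Lemma \ref{l:link} b), so small that $I_{\g_-}(\vp_{\e,\sigma})\le-C_0-2$ on $X_j$. Let $\mathcal G$ be the set of continuous maps from the cone over $X_j$ to $\cH$, with the $C^\infty$ topology, which equal $\vp_{\e,\sigma}$ on the base. It is non-empty since $\cH$ is convex. Define
$$
c(\g)=\inf_{g\in\mathcal G}\max I_\g\circ g,\qquad\g\in[\g_-,\g_+].
$$
By Lemma \ref{l:link}, $c(\g)\ge c(\g_+)\ge-C_0$. The function $c$ is non-increasing, hence differentiable almost everywhere. So Theorem \ref{t:main} follows from the next proposition. Its proof combines Struwe's argument \cite{st} with the monotonicity of the Ricci iteration \cite{ru}, \cite{be}.

\begin{pro}\label{p:crit}
If $c$ is differentiable at $\g\in(\g_-,\g_+)$, then \eqref{eq:main} has a smooth solution.
\end{pro}

\begin{proof}
For $\psi\in\cH$ consider the free energy
$$
\cF_\g(\psi)=\frac1\g\Ent(\MA(\psi)|\mu)+\int\psi\MA(\psi)-\cE(\psi).
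$$
A direct computation gives
\begin{equation}\label{eq:FI}
\cF_\g(\psi)-I_\g(\psi)=\frac1\g\Ent(\MA(\psi)|\mu_\g(\psi))\ge0 .
\end{equation}

Let $\g'=\g-\delta$, with $\delta>0$ small. For $\vp\in\cH$ put $\nu=\mu_{\g'}(\vp)$. By Yau's theorem \cite{ya} there is a unique $R\vp\in\cH$ with $\MA(R\vp)=\nu$ and $\int R\vp\,d\mu=0$. It depends continuously on $\vp$. Jensen's inequality gives
$$
I_{\g'}(\psi)\le\frac1{\g'}\Ent(\nu|\mu)+\int\psi\,d\nu-\cE(\psi)\qquad\text{for all }\psi\in\cH,
$$
with equality at $\psi=\vp$. The right side is convex in $\psi$ and is minimized at $R\vp$. Therefore
\begin{equation}\label{eq:iter}
\cF_{\g'}(R\vp)\le I_{\g'}(\vp),\qquad I_{\g'}\big((1-s)\vp+sR\vp\big)\le I_{\g'}(\vp)\quad\text{for }0\le s\le1 .
\end{equation}

By differentiability there is $g\in\mathcal G$ with $\max I_{\g'}\circ g\le c(\g)+M\delta$, where $M$ does not depend on $\delta$. Let $s$ be a continuous function from the cone to $[0,1]$, equal to $0$ where $I_{\g'}\circ g\le-C_0-2$ and to $1$ where $I_{\g'}\circ g\ge-C_0-1$. Then $\tilde g=(1-s)g+sRg$ belongs to $\mathcal G$.

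So $I_\g\circ\tilde g\ge c(\g)$ at some point of the cone. By \eqref{eq:iter} we have $I_{\g'}\circ g\ge-C_0$ at that point, and hence $s=1$. Let $\vp$ be the value of $g$ there, and let $\psi=R\vp$. Then
$$
c(\g)\le I_\g(\psi)\le\cF_\g(\psi)\le\cF_{\g'}(\psi)\le I_{\g'}(\vp)\le c(\g)+M\delta .
$$
Each difference in this chain is at most $M\delta$. By the definition of $\cF$ and by \eqref{eq:FI}, this gives
$$
\Ent(\MA(\psi)|\mu)\le M\g^2,\qquad\Ent(\MA(\psi)|\mu_\g(\psi))\le M\g\delta .
$$
We let $\delta\to0$ and apply Proposition \ref{p:comp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ke}]
Apply Theorem \ref{t:main} to a countable $C^\infty$-dense set of volume forms. For almost every $\g$ in \eqref{eq:win}, the map
$$
G(\vp)=\log(\omega_\vp^n/\omega^n)+\g\vp
$$
then has dense image in $C^\infty(X)$. Its linearization at $\vp$ is $\tr_{\omega_\vp}dd^c+\g$. After removing countably many $\g$, this operator is invertible at $\vp=0$.

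By the analytic Fredholm theorem, for each $\vp\in\cH$ it is invertible at $s\vp$ for all but finitely many $s\in[0,1]$. By the implicit function theorem and elliptic regularity, the interior of the image of $G$ is dense. Finally, $\Ric\omega_\vp-\g\omega_\vp=\Ric\omega-\g\omega-dd^cG(\vp)$.
\end{proof}

\begin{rem}
(a) The null set of parameters in Theorem \ref{t:main} may depend on $\mu$. For $n=1$ it is removed by blow-up analysis, which gives compactness of solutions at non-integer masses. We do not prove such a compactness theorem for $n\ge2$.

(b) For projective $X$ we do not know whether one can take $\e_j=0$. By the proof of Proposition \ref{p:lb}, it would suffice that $\Gamma(t,1,1)$ be nef, with $t^nV=j+1$, for some $x$ and every $y\in Y_x$. For rational classes, \cite{oai} gives this for very general $y$ only.

(c) We have treated smooth volume forms. The counterpart of the singular sources of \cite{mr} is a density vanishing along a divisor, for which the estimate of Lemma \ref{l:test} fails at points of the divisor. That case is not covered here.
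\end{rem}

\begin{thebibliography}{99}

\bibitem{az} H. Abban, Z. Zhuang, K-stability of Fano varieties via admissible flags, Forum Math. Pi 10 (2022).

\bibitem{au} T. Aubin, R\'eduction du cas positif de l'\'equation de Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes \`a la d\'emonstration d'une in\'egalit\'e, J. Funct. Anal. 57 (1984).

\bibitem{be} R. Berman, A thermodynamical formalism for Monge-Amp\`ere equations, Moser-Trudinger inequalities and K\"ahler-Einstein metrics, Adv. Math. 248 (2013).

\bibitem{bb} R. Berman, B. Berndtsson, Moser-Trudinger type inequalities for complex Monge-Amp\`ere operators and Aubin's ``hypoth\`ese fondamentale'', arXiv:1109.1263.

\bibitem{bbegz} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties, J. Reine Angew. Math. 751 (2019).

\bibitem{bn} B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations, Ann. of Math. 169 (2009).

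\bibitem{ca} F. Campana, Alg\'ebricit\'e et compacit\'e dans l'espace des cycles d'un espace analytique complexe, Math. Ann. 251 (1980).

\bibitem{cl} W. Chen, C. Li, Prescribing Gaussian curvatures on surfaces with conical singularities, J. Geom. Anal. 1 (1991).

\bibitem{ch} X.X. Chen, The space of K\"ahler metrics, J. Differential Geom. 56 (2000).

\bibitem{da} T. Darvas, The Mabuchi completion of the space of K\"ahler potentials, Amer. J. Math. 139 (2017).

\bibitem{dz} T. Darvas, K. Zhang, Twisted K\"ahler-Einstein metrics in big classes, Comm. Pure Appl. Math. 77 (2024); Demailly-Koll\'ar continuity on klt pairs, and applications to alpha and delta invariants, arXiv:2608.23505.

\bibitem{de92} J.-P. Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. 1 (1992).

\bibitem{de93} J.-P. Demailly, A numerical criterion for very ample line bundles, J. Differential Geom. 37 (1993).

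\bibitem{debook} J.-P. Demailly, Complex analytic and differential geometry, online book.

\bibitem{dk} J.-P. Demailly, J. Koll\'ar, Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem{dp} J.-P. Demailly, M. P\u aun, Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold, Ann. of Math. 159 (2004).

\bibitem{dwz} J. Deng, X.-J. Wang, B. Zhou, Moser-Trudinger inequalities and the complex Monge-Amp\`ere mean field equation, arXiv:2611.22876.

\bibitem{djlw} W. Ding, J. Jost, J. Li, G. Wang, Existence results for mean field equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999).

\bibitem{dj} Z. Djadli, Existence result for the mean field problem on Riemann surfaces of all genuses, Commun. Contemp. Math. 10 (2008).

\bibitem{dm} Z. Djadli, A. Malchiodi, Existence of conformal metrics with constant $Q$-curvature, Ann. of Math. 168 (2008).

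\bibitem{ec} T. Eckl, K\"ahler packings and Seshadri constants on projective complex surfaces, arXiv:1409.3664.

\bibitem{ekl} L. Ein, O. K\"uchle, R. Lazarsfeld, Local positivity of ample line bundles, J. Differential Geom. 42 (1995).

\bibitem{ev} M. Entov, M. Verbitsky, Unobstructed symplectic packing for tori and hyper-K\"ahler manifolds, J. Topol. Anal. 8 (2016).

\bibitem{fu} A. Fujiki, Closedness of the Douady spaces of compact K\"ahler spaces, Publ. RIMS 14 (1978); Countability of the Douady space of a complex space, Japan. J. Math. 5 (1979); On the Douady space of a compact complex space in the category $\mathcal C$, Nagoya Math. J. 85 (1982).

\bibitem{ki} C.O. Kiselman, The partial Legendre transformation for plurisubharmonic functions, Invent. Math. 49 (1978).

\bibitem{ko} S. Ko\l odziej, The complex Monge-Amp\`ere equation, Acta Math. 180 (1998).

\bibitem{ku} O. K\"uchle, Multiple point Seshadri constants and the dimension of adjoint linear series, Ann. Inst. Fourier 46 (1996).

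\bibitem{ks} O. K\"uchle, A. Steffens, Bounds for Seshadri constants, arXiv:alg-geom/9601018.

\bibitem{mr} A. Malchiodi, D. Ruiz, New improved Moser-Trudinger inequalities and singular Liouville equations on compact surfaces, Geom. Funct. Anal. 21 (2011).

\bibitem{oai} OpenAI, Maximal Seshadri constants on arbitrary polarized surfaces; Maximal multipoint Seshadri constants in higher dimensions, preprints (2026), github.com/openai/math.

\bibitem{pa} M. P\u aun, Sur l'effectivit\'e num\'erique des images inverses de fibr\'es en droites, Math. Ann. 310 (1998).

\bibitem{ru} Y. Rubinstein, Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics, Adv. Math. 218 (2008).

\bibitem{st} M. Struwe, The existence of surfaces of constant mean curvature with free boundaries, Acta Math. 160 (1988).

\bibitem{sz} G. Sz\'ekelyhidi, Greatest lower bounds on the Ricci curvature of Fano manifolds, Compos. Math. 147 (2011).

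\bibitem{szt} G. Sz\'ekelyhidi, V. Tosatti, Regularity of weak solutions of a complex Monge-Amp\`ere equation, Anal. PDE 4 (2011).

\bibitem{wn} D. Witt Nystr\"om, Okounkov bodies and the K\"ahler geometry of projective manifolds, arXiv:1510.00510.

\bibitem{ya} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I, Comm. Pure Appl. Math. 31 (1978).

\bibitem{zh} K. Zhang, A quantization proof of the uniform Yau-Tian-Donaldson conjecture, J. Eur. Math. Soc. 26 (2024).

\end{thebibliography}

\end{document}
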